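\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\inn}{{\rm in}}
\newcommand{\no}{\noindent}
\newcommand{\qed}{\hfill\rule{2.5mm}{2.5mm}\medskip}
\newtheorem{theo}{\bf THEOREM}[section]
\newtheorem{lem}[theo]{\bf LEMMA}
\newtheorem{pro}[theo]{\bf PROPOSITION}
\newtheorem{cor}[theo]{\bf COROLLARY}
\numberwithin{equation}{section}

\begin{document}

\title{Type II blow-up at arbitrary speed for semilinear wave equations in the whole energy-supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\no We show that the focusing semilinear wave equation has solutions which blow up faster than the associated ODE, in every dimension $N\ge3$ and for every energy-supercritical power. The data are smooth, radial and compactly supported. The rate can be prescribed, and it can exceed any given function. In particular, type II blow-up occurs in dimension three and below the Joseph--Lundgren exponent, where it is excluded for the radial heat equation. We also obtain every power rate faster than the ODE rate from data of finite smoothness, with a regularity threshold which is sharp below the Joseph--Lundgren exponent. The same results hold for wave maps in dimension $d\ge3$ and Yang--Mills fields in dimension $d\ge5$. The proof takes the radius, rather than the time, as the evolution variable.
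\end{abstract}

\section{Introduction}

We are concerned with the blow-up rate for the semilinear wave equation
\begin{equation}\label{nlw}
\left\{\begin{array}{l}
\partial_{tt}u=\Delta u+|u|^{p-1}u,\qquad (x,t)\in\R^N\times[-T,0),\\[1mm]
(u,\partial_tu)(-T)=(u_0,u_1),
\end{array}\right.
\end{equation}
with an energy-supercritical power
\begin{equation}\label{super}
p>p_S\equiv\frac{N+2}{N-2},\qquad N\ge3.
\end{equation}
The origin of time is placed at the blow-up time. Solutions of (\ref{nlw}) are real, continuous in the energy space, and bounded on $\R^N\times[-T,t]$ for each $t<0$. They are unique in this class. We set
\[
\ell=\frac2{p-1},\qquad s_c=\frac N2-\ell,\qquad \alpha=s_c-1,
\]
so that (\ref{super}) reads $\alpha>0$. The ODE $u''=u^p$ blows up like $|t|^{-\ell}$. Blow-up is of {\it type I} if $|t|^\ell\|u(t)\|_{L^\infty}$ is bounded, and of {\it type II} otherwise.

\medskip

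\no When $p\le1+\frac4{N-1}$, Merle and Zaag \cite{MZ1,MZ2,MZ3} proved that every solution grows at the ODE rate near a non characteristic point, the growth being measured by averages over sections of the light cone. Hamza and Zaag \cite{HZ} found a Lyapunov functional which keeps this result under lower order perturbations at the conformal exponent $1+\frac4{N-1}$. Between that exponent and $p_S$, upper bounds are given in \cite{KSV,HZ2}. For $p=p_S$, type II solutions were constructed by Krieger, Schlag and Tataru \cite{KST}; see also \cite{KS,DHKS,HR,J}.

\medskip

\no Much less is known under (\ref{super}). The ODE blow-up is stable \cite{DS,O,KL}, and there are other self-similar solutions \cite{BMW,DD}. In the simulations of \cite{BCT} for $N=3$ and $p=7$, both the generic and the threshold blow-up are self-similar. All these solutions are of type I.

To describe the known type II examples, let $Q$ be the radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$, and write
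\[
Q_\lambda(x)=\lambda^{-\ell}Q(x/\lambda),\qquad Q_0(x)=c_\infty|x|^{-\ell},\qquad c_\infty^{p-1}=\ell(N-2-\ell).
\]
As $\lambda\to0$, $Q_\lambda$ tends to the singular steady state $Q_0$. The speed of convergence is governed by
\begin{equation}\label{gamma}
\gamma=\alpha-\sqrt{\max(\alpha^2-\mu,0)}>0,\qquad\mbox{where }\mu=2(N-2-\ell).
\end{equation}
The convergence is oscillatory when $\alpha^2<\mu$. This condition means that $p$ is below the Joseph--Lundgren exponent $p_{JL}$ of \cite{JL}, which is infinite for $N\le10$.

For $N\ge11$ and suitable $p>p_{JL}$, Collot \cite{C} constructed smooth solutions which concentrate $Q_{\lambda(t)}$ at the quantized rates $\lambda\sim c|t|^{j/\gamma}$, with $j$ an integer. His work follows \cite{HV} and \cite{MRR} on the heat and Schr\"odinger equations. Other examples are obtained by adding dummy variables to solutions in lower dimension. To our knowledge, no type II solution was known for $N=3$ and $p>5$, and no radial one for $p_S<p<p_{JL}$. For the heat equation in a ball, Matano and Merle \cite{MM} proved that radial type II blow-up is impossible in this range.

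\medskip

\no The method of \cite{C} does not extend to $p<p_{JL}$. It controls the flow near $Q$ forward in time, and uses the positivity of $-\Delta-pQ^{p-1}$. Below $p_{JL}$, this operator has infinitely many negative eigenvalues. We avoid the difficulty by not solving forward in time. For radial functions, (\ref{nlw}) is also hyperbolic in the variable $r=|x|$. In that direction $Q_0$ turns out to be {\it stable}, for every supercritical power. Exchanging the two variables of a one-dimensional wave equation is a classical device in control theory, see for instance \cite{Z}. We use it in two steps.

\medskip

{\bf Part 1: Near the axis.} We prescribe $u(0,t)=\lambda(t)^{-\ell}$ and solve outwards. If $\lambda$ varies slowly, the solution follows $Q_{\lambda(t)}$ until $r$ is a large multiple of $\lambda(t)$. There, it is close to $Q_0$.

\medskip

{\bf Part 2: Away from the axis.} The difference $r^\ell(u-Q_0)$ solves an equation which is damped as $r$ increases. The damping yields existence up to a fixed radius. It also compensates for the growth of the time derivatives at the small scale $\lambda(t)$, and this is what makes the Cauchy data smooth.

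\medskip

\no We call $\lambda:(-1,1)\to[0,\infty)$ {\it admissible} if $\lambda>0$ on $(-1,0)$, $\lambda(0)=0$, and $\lambda^a\in C^\infty$ for every $a>0$. For example, $\lambda=e^{-1/m}$ is admissible whenever $m\ge0$ is smooth, positive on $(-1,0)$ and zero at $0$. No monotonicity is required. Our main result is the following.

\begin{theo}\label{t1}(Type II blow-up from smooth data at a prescribed rate)\\
Assume (\ref{super}) and let $\lambda$ be admissible. There exist $T>0$ and radial $u_0,u_1\in C_c^\infty(\R^N)$ such that (\ref{nlw}) has a classical solution $u$ with the following properties.

i) $u$ is bounded outside every neighborhood of $(0,0)$, and
\begin{equation}\label{prof}
u(0,t)=\lambda(t)^{-\ell},\qquad \frac{u(x,t)}{Q_{\lambda(t)}(x)}\to1\quad\mbox{as }(x,t)\to(0,0).
\end{equation}
In particular $\|u(t)\|_{L^\infty}\sim\lambda(t)^{-\ell}$, and the blow-up is of type II.

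ii) $u$ extends as a $C^\infty$ solution to a full space-time neighborhood of $(0,0)$, minus the set $\{(0,t)\,|\,\lambda(t)=0\}$.
\end{theo}

\begin{cor}\label{c1}(No upper bound on the blow-up rate)\\
Assume (\ref{super}). For any continuous $\Theta:[-1,0)\to(0,\infty)$, some solution of (\ref{nlw}) with radial $C_c^\infty$ data blows up at time $0$ and satisfies $\|u(t)\|_{L^\infty}\ge\Theta(t)$ for $-T\le t<0$.
\end{cor}

Admissible functions vanish to infinite order at $0$. Power rates are governed by the exponent
\[
s_k=s_c+(k-1)\gamma
\]
and by the local regularity property
\begin{equation}\label{reg}
(u,\partial_tu)\in C\big([-T,0);H^s\times H^{s-1}(B(0,2T))\big).
\end{equation}

\begin{theo}\label{t2}(Power rates and their regularity threshold)\\
Assume (\ref{super}).

i) Let $k>1$ and $s_c<s<s_k$. There exist $T>0$ and radial, compactly supported $(u_0,u_1)\in H^s\times H^{s-1}$ whose solution satisfies (\ref{reg}) and item i) of theorem \ref{t1} with $\lambda(t)=|t|^k$.

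ii) Assume in addition that $\alpha^2<\mu$, that is $p<p_{JL}$. Let $\lambda$ be positive and $C^1$ on $(-T,0)$, with $\lambda(t)=o(|t|)$ and $t\lambda'(t)/\lambda(t)\to k\in[1,\infty)$ as $t\to0$. Let $u$ be a radial solution in $B(0,2T)\times(-T,0)$ which satisfies (\ref{reg}) for some $s\ge1$, and
\[
\sup_{0<|x|\le|t|}\Big|\frac{u(x,t)}{Q_{\lambda(t)}(x)}-1\Big|\to0\quad\mbox{as }t\to0.
\]
Then $s\le s_k$.
\end{theo}

Thus, below $p_{JL}$, a smooth radial solution cannot concentrate $Q$ in this way at any power rate faster than the self-similar one, although it can do so at every admissible rate.

\medskip

\no The proofs use little about the nonlinearity. Corotational wave maps $\R^{1+d}\to\mathbb S^d$ and equivariant Yang--Mills fields on $\R^{1+d}$ obey, respectively,
\begin{eqnarray}
\partial_{tt}\psi&=&\partial_{rr}\psi+\frac{d-1}r\partial_r\psi-\frac{d-1}{2r^2}\sin2\psi,\label{wm}\\
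\partial_{tt}\psi&=&\partial_{rr}\psi+\frac{d-3}r\partial_r\psi-\frac{d-2}{r^2}\psi(\psi-1)(\psi-2).\label{ym}
\end{eqnarray}
Self-similar blow-up for these equations goes back to \cite{S,CST}. Supercritical type II wave maps were constructed for $d\ge7$ in \cite{GIN}.

\begin{theo}\label{t3}(Wave maps and Yang--Mills fields)\\
Theorems \ref{t1} and \ref{t2} and corollary \ref{c1} hold for (\ref{wm}) with $d\ge3$ and for (\ref{ym}) with $d\ge5$. Here $u=r^{-\ell}\psi$ is viewed as a radial function on $\R^N$ with $N=d+2$, $Q$ is the stationary solution with $Q(0)=1$, and
\[
(\ell,c_\infty,\mu)=(1,\tfrac\pi2,d-1)\ \mbox{ for (\ref{wm})},\qquad(\ell,c_\infty,\mu)=(2,1,d-2)\ \mbox{ for (\ref{ym})}.
\]
The condition $\alpha^2<\mu$ means $d\le6$ for (\ref{wm}) and $d\le9$ for (\ref{ym}).
\end{theo}

\no{\bf Remark 1.1.}

\no$\bullet$ With $\lambda=e^{-1/t^2}$, theorem \ref{t1} gives a solution which is smooth in a punctured neighborhood of its singular point. That point is non characteristic, and is a locally naked singularity in the terminology of \cite{KL}.

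\no$\bullet$ Our lower bounds concern the sup norm. They do not contradict averaged estimates of the form proved in \cite{MZ3,HZ}. Indeed, in similarity variables our solutions converge to $Q_0$, which belongs to $H^1_{loc}$ under (\ref{super}).

\no$\bullet$ Some authors reserve the name type II for blow-up with a bounded $\dot H^{s_c}\times\dot H^{s_c-1}$ norm, which is excluded for radial solutions when $N=3$ in \cite{DKM}. That norm is unbounded here, as it is in \cite{C}.

\no$\bullet$ We make no stability claim, and we expect these solutions to be very unstable. A continuum of rates tied to the smoothness of the data across the light cone was first found, for $p=p_S$, in \cite{KST}.

\medskip

\no In section 2 we construct the solution near the axis. In section 3 we continue it outwards and prove all the existence statements. Section 4 contains the proof of ii) of theorem \ref{t2}. An elementary regularity lemma is left to appendix A.

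\section{The solution near the axis}

\subsection{A common setting for the three equations}

From now on we consider radial solutions of
\begin{equation}\label{gen}
\partial_{tt}u=\Delta u+G(|x|,u),\qquad x\in\R^N,
\end{equation}
under the following hypotheses.

\medskip

\no$(H_1)$ The function $G(|x|,u)$ is $C^1$ on $\R^N\times\R$ and $C^\infty$ on $\R^N\times(0,\infty)$. For $r>0$ we have $G(r,u)=r^{-\ell-2}g(r^\ell u)$, where $g(0)=0$, $\ell>0$ and $\alpha=\frac{N-2}2-\ell>0$.

\medskip

\no$(H_2)$ Let $h(\psi)=g(\psi)-\ell(N-2-\ell)\psi$. There exist $0<c_\infty<c_1$ such that $h<0$ on $(0,c_\infty)$, $h>0$ on $(c_\infty,c_1)$, $\int_0^{c_1}h=0$ and $\mu=h'(c_\infty)>0$.

\medskip

\no With $D=r\partial_r$, the function $\psi=r^\ell u$ solves
\begin{equation}\label{psi}
D^2\psi+2\alpha D\psi-r^2\partial_{tt}\psi+h(\psi)=0.
\end{equation}
The hypotheses hold in our three cases:
\[
\begin{array}{lll}
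(\ref{nlw}):&G=|u|^{p-1}u,&c_1^{p-1}=\frac{p+1}2c_\infty^{p-1},\\[1mm]
(\ref{wm}):&G=(d-1)\frac{2ru-\sin(2ru)}{2r^3},&c_1=\pi,\\[1mm]
(\ref{ym}):&G=(d-2)(3u^2-r^2u^3),\quad&c_1=2.
\end{array}
\]
So theorem \ref{t3} will need no separate proof. The number $\gamma$ is defined from $\alpha$ and $\mu$ as in (\ref{gamma}).

We use the standard Moser estimates (see \cite[Chapter 2]{BCD}). For $a\ge0$ and $F$ smooth with $F(0)=0$,
\begin{gather*}
\|f_1f_2\|_{H^a}\le C\big(\|f_1\|_{L^\infty}\|f_2\|_{H^a}+\|f_2\|_{L^\infty}\|f_1\|_{H^a}\big),\\
\|F(f)\|_{H^a}\le C(\|f\|_{L^\infty})\|f\|_{H^a}.
\end{gather*}
They also hold on a circle or a smooth bounded domain, where $F$ may depend smoothly on the point.

The first lemma is classical.

\begin{lem}\label{lQ}
The radial stationary solution $Q$ of (\ref{gen}) with $Q(0)=1$ is global, smooth and positive. For every $\beta<\gamma$, the function $q=r^\ell Q$ satisfies $|q-c_\infty|+|Dq|=O(r^{-\beta})$ as $r\to\infty$.
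\end{lem}
{\it Proof:} The quantity $E=\frac12(Dq)^2+\int_0^qh$ tends to $0$ as $r\to0$, and $DE=-2\alpha(Dq)^2$. Since $Dq>0$ for small $r$, we have $E<0$ for all $r>0$. Hence $q$ stays in $(0,c_1)$ and $Dq$ is bounded. For $r\ge1$, the bound $E\le E(1)$ keeps $q$ in a compact subset of $(0,c_1)$. By LaSalle's principle, $(q,Dq)\to(c_\infty,0)$. The linearization at this point, in the variable $\log r$, has eigenvalues $-\alpha\pm\sqrt{\alpha^2-\mu}$. This gives the rate.\qed

In the three cases above $g>0$ on $(0,c_1)$, so that $Q$ is decreasing and $\|Q\|_{L^\infty}=1$.

\subsection{The Cauchy problem with data on the axis}

For $\theta\in(0,1)$ we introduce the following condition on $\lambda$.

\medskip

\no$(A_\theta)$ The function $\lambda\ge0$ is continuous on $[-\frac12,\frac12]$ and $\lambda(0)=0$. On $\{\lambda>0\}$ it is smooth and satisfies $|\partial_t^j\log\lambda|\le C_j\lambda^{-j\theta}$ for all $j\ge1$.

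\medskip

\no The function $|t|^k$ satisfies $(A_{1/k})$. An admissible function satisfies $(A_\theta)$ for every $\theta$, because $m=\lambda^\theta$ is smooth and so $|\partial_t^j\log m|\le C_jm^{-j}$. Under $(A_\theta)$, the function $\lambda^\theta$ is Lipschitz. Consequently,
\begin{equation}\label{lip}
\mbox{the Lipschitz constant of $\lambda$ on $[-\delta,\delta]$ tends to $0$ with $\delta$.}
\end{equation}
By a {\it triangle} we mean a set of the form $\{(r,t)\,|\,r\ge0,\ r+|t-t_0|<r_0\}$. Triangles are the domains of determinacy for the evolution in $r$.

\begin{lem}\label{lu}
Two smooth radial solutions of (\ref{gen}) in a triangle which agree at $r=0$ agree in the whole triangle.
\end{lem}
{\it Proof:} Decrease $r_0$ slightly. The difference $w$ satisfies $\partial_{rr}w+\frac{N-1}r\partial_rw-\partial_{tt}w=O(|w|)$. Let
\[
E(r)=\int_{|t-t_0|<r_0-r}\big((\partial_rw)^2+(\partial_tw)^2+w^2\big)dt.
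\]
In $E'$, the boundary terms and the term coming from $\frac{N-1}r\partial_rw$ are nonpositive. Thus $E'\le CE$. Since $E(0)=0$, we get $w=0$.\qed

\begin{pro}\label{pin}(The inner solution)\\
Assume $(A_\theta)$ and let $A\ge1$. There exist $\lambda_A>0$ and a smooth positive radial solution $u^\inn$ of (\ref{gen}) in
\[
\Omega_A=\{|t|<\tfrac14,\ \lambda(t)<\lambda_A,\ r<A\lambda(t)\}
\]
with $u^\inn(0,t)=\lambda(t)^{-\ell}$. With $\psi^\inn=r^\ell u^\inn$, we have in $\Omega_A$
\begin{gather}
\Big|\frac{u^\inn}{Q_\lambda}-1\Big|+\big|D\big(\psi^\inn-q(r/\lambda)\big)\big|\le C_A\lambda^{1-\theta},\label{in1}\\
|\partial_t^j\psi^\inn|+|\partial_t^jD\psi^\inn|\le C_{A,j}\lambda^{-j\theta}\qquad(j\ge0).\label{in2}
\end{gather}
The solutions obtained for different values of $A$ or $\theta$ agree on their common domain.
\end{pro}
{\it Proof:} Fix $|t_0|<\frac14$ with $0<\lambda_0=\lambda(t_0)\le1$, and set $\varepsilon=\lambda_0^{1-\theta}$. No constant below depends on $t_0$. We look for
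\[
u(r,t)=\lambda_0^{-\ell}U(\rho,\tau),\qquad\rho=\frac r{\lambda_0},\qquad\tau=\frac{t-t_0}{\lambda_0^\theta}.
\]
By $(H_1)$, the problem becomes
\begin{equation}\label{U}
\partial_{\rho\rho}U+\frac{N-1}\rho\partial_\rho U-\varepsilon^2\partial_{\tau\tau}U+G(\rho,U)=0,\qquad U(0,\tau)=a(\tau),
\end{equation}
where $a(\tau)=\big(\lambda_0/\lambda(t_0+\lambda_0^\theta\tau)\big)^\ell$. Since $\lambda^\theta$ is Lipschitz, there is $c\in(0,\frac18)$ such that $\frac12\le a\le2$ for $|\tau|\le2c$. By $(A_\theta)$, each derivative of $a$ is bounded there. Using a fixed cut-off, we modify $a$ outside $[-c,c]$ into a $2\pi$-periodic function with the same properties.

For $\varepsilon=0$, the solution of (\ref{U}) is $U^0=aQ(a^{1/\ell}\rho)$. For $\rho\le A$, its values lie in a fixed compact subset of $(0,\infty)$. We modify $G$ for $u$ outside a neighborhood of this set, so that it becomes smooth with bounded derivatives.

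Consider the linear problem
\[
\partial_{\rho\rho}W+\tfrac{N-1}\rho\partial_\rho W-\varepsilon^2\partial_{\tau\tau}W=F,\qquad W=\partial_\rho W=0\ \mbox{ at }\rho=0.
\]
The $n$-th Fourier coefficient $y$ of $W$ must solve $(\rho^{N-1}y')'=\rho^{N-1}(F_n-\varepsilon^2n^2y)$, which is a Volterra equation after two integrations. Its solution satisfies $(|y'|^2+\varepsilon^2n^2|y|^2)'\le2|F_n||y'|$, hence $|y'(\rho)|\le\int_0^\rho|F_n|$. So the linear problem has a solution $W=\mathcal SF$, and for $\rho\le A$ and every $m$,
\begin{equation}\label{S}
\|W(\rho)\|_{H^m}+\|\partial_\rho W(\rho)\|_{H^m}\le(1+A)\int_0^\rho\|F(\rho')\|_{H^m}d\rho'.
\end{equation}
This bound is uniform in $\varepsilon$. Define $W_0=0$ and
\[
W_{i+1}=\mathcal S\big(\varepsilon^2\partial_{\tau\tau}U^0+G(\rho,U^0)-G(\rho,U^0+W_i)\big).
\]
The nonlinear term is globally Lipschitz on $L^2$, so the iterates converge in $C^1([0,A];L^2)$ to some $W$. Its $H^1$ norm is at most $C\|W_i\|_{H^1}$. Hence (\ref{S}) and Gronwall's lemma bound the iterates by $C\varepsilon^2$ in $H^1$, and therefore in $L^\infty$. The Moser estimate now allows the same argument in each $H^m$, and we obtain
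\begin{equation}\label{W}
\sup_{\rho\le A}\big(\|W(\rho)\|_{H^m}+\|\partial_\rho W(\rho)\|_{H^m}\big)\le C_{A,m}\varepsilon^2.
\end{equation}
We choose $\lambda_A\le 1$ so small that, for $\lambda_0<\lambda_A$, the modification of $G$ is inactive and $A\varepsilon\le c$. Then $U=U^0+W$ is positive and solves (\ref{U}).

Let us view $U$ as a function of $(y,\tau)$, with $y\in\R^N$ and $|y|=\rho$. All the $\partial_\tau^jU$ are $C^1$, and in the sense of distributions
\[
\Delta_{y,\tau}\partial_\tau^jU=(1+\varepsilon^2)\partial_\tau^{j+2}U-\partial_\tau^j\big(G(|y|,U)\big).
\]
If they are all $C^m$, then they are all $C^{m+1}$ by elliptic regularity. Thus $U$ is smooth.

Since $A\varepsilon\le c$, we have a smooth solution in the triangle $\{r+|t-t_0|<A\lambda_0\}$ which equals $\lambda^{-\ell}$ on the axis. A nonempty intersection of two triangles is a triangle. By lemma \ref{lu}, the solutions attached to different $t_0$, $A$ and $\theta$ fit together. Finally, (\ref{in1}) and (\ref{in2}) at time $t_0$ follow from (\ref{W}) at $\tau=0$, where $U^0=Q$.\qed

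When $\lambda$ is admissible, we define $\Omega_A$ using $\theta=\frac12$. Then (\ref{in2}) holds on this same set for {\it every} $\theta\in(0,1)$, with constants depending on $\theta$. Indeed, the proposition gives it where $\lambda(t)$ is below a threshold depending on $\theta$. Above that threshold, it follows from the case $\theta=\frac12$.

\section{The solution away from the axis}

We write $\psi=c_\infty+v$. Equation (\ref{psi}) becomes
\begin{equation}\label{v}
Lv=\cN(v),\qquad L=D^2+2\alpha D+\mu-r^2\partial_{tt},
\end{equation}
where $\cN(v)=\mu v-h(c_\infty+v)$. Note that $\cN$ is smooth for $v>-c_\infty$ and that $\cN(0)=\cN'(0)=0$. We first invert $L$. We then solve (\ref{v}) and study the regularity of the solution.

\subsection{Linear estimates}

Let $\nu^2=\alpha^2-\mu$ with ${\rm Re}\,\nu\ge0$, so that $\gamma=\alpha-{\rm Re}\,\nu$. If $V=r^{\alpha+1/2}v$, then
\begin{equation}\label{V}
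\partial_{rr}V-\partial_{tt}V-\frac{\nu^2-\frac14}{r^2}V=r^{\alpha-3/2}Lv.
\end{equation}
The Riemann function of this operator is classical (see \cite{Co}). It equals $P(Z)$, where
\[
Z=\frac{r^2+r'^2-(t-t')^2}{2rr'}
\]
and $P=P_{\nu-1/2}$ is the Legendre function. That is, $P$ is the real solution of $(Z^2-1)P''+2ZP'=(\nu^2-\frac14)P$ which is analytic at $1$ with $P(1)=1$. To check this formula, note that $Z=1$ on the characteristics through $(r',t')$, and that
\[
r^2\big((\partial_rZ)^2-(\partial_tZ)^2\big)=Z^2-1,\qquad r^2(\partial_{rr}Z-\partial_{tt}Z)=2Z.
\]
Accordingly, we define
\begin{gather*}
K(r,r',t-t')=\frac1{2r'}\Big(\frac{r'}r\Big)^{\alpha+1/2}P(Z)\,{\bf 1}_{\{|t-t'|<r-r'\}},\\
\cG F(r,t)=\int_0^r\!\!\int_\R K(r,r',t-t')F(r',t')\,dt'\,\frac{dr'}{r'}.
\end{gather*}

\begin{lem}\label{lK}
Let $0<\beta<\gamma$, $\kappa=\alpha+\frac12-\beta$ and $0<r'<r$.

i) We have $\|K(r,r',\cdot)\|_{L^1}\le C(r'/r)^\beta$. If $\alpha^2<\mu$, this also holds for $\beta=\alpha$.

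ii) With $\langle\xi\rangle=(1+\xi^2)^{1/2}$, the Fourier transform of $K$ in $t$ satisfies
\[
\langle r\xi\rangle^\kappa|\widehat K(r,r',\xi)|\le C(r'/r)^\beta\langle r'\xi\rangle^\kappa.
\]

iii) Let $F$ be bounded and continuous in the part $r>0$ of a triangle. Then $\cG F$ is the only bounded continuous solution of $Lv=F$ there, in the sense of distributions.
\end{lem}
{\it Proof:} i) Infinity is a regular singular point of Legendre's equation, with solutions behaving like $Z^{-1/2\pm\nu}$, up to a logarithm. Hence $|P(Z)|\le CZ^{\alpha-\beta-1/2}$ for $Z\ge1$. If $\nu$ is imaginary and nonzero, this remains true for $\beta=\alpha$. On the support of $K$,
\[
\frac{r^2-(t-t')^2}{2rr'}\le Z\le\frac r{r'}.
\]
We use the upper or the lower bound according to the sign of $\alpha-\beta-\frac12$, a number which is at least $-\frac12$. In both cases $\int|P(Z)|dt'\le Cr(r/r')^{\alpha-\beta-1/2}$, and i) follows.

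ii) The function $y(r)=\widehat K(r,r',\xi)$ solves
\[
(D^2+2\alpha D+\mu+r^2\xi^2)y=0,\qquad y(r')=0,\quad Dy(r')=1.
\]
By scaling and continuity we may take $|\xi|=1$. For $r\le1$, this is a system with constant coefficients in $\log r$, whose eigenvalues have real part at most $-\gamma$, perturbed by the integrable coefficient $r^2$. Gronwall's lemma gives $|y|+|Dy|\le C(r'/r)^\beta$ for $r'\le r\le1$.

For $r\ge1$, the function $Y=r^{\alpha+1/2}y$ solves $Y''+Y=(\nu^2-\frac14)r^{-2}Y$. So $|Y|+|Y'|$ is bounded by a constant times its value at $\max(1,r')$. We get $|y|\le Cr'^\beta r^{-\alpha-1/2}$ if $r'\le1\le r$, and $|y|\le Cr'^{\alpha-1/2}r^{-\alpha-1/2}$ if $1\le r'\le r$. These three bounds imply ii).

iii) By Riemann's formula, $L\cG F=F$ when $F$ vanishes near the axis. The general case follows by truncation, thanks to i). Boundedness and continuity of $\cG F$ also follow from i).

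Now let $v$ be bounded and continuous, with $Lv=0$. After mollifying in $t$ and shrinking the triangle slightly, we may assume that $v$ is smooth for $r>0$ and that $\partial_{tt}v$ is bounded. Then $v$ and $(D^2+2\alpha D)v$ are bounded. By interpolation on unit intervals of the variable $\log r$, so is $Dv$ near the axis. Fix a smooth $\chi_0:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. The function $L(\chi_0(r/\varepsilon)v)$ is bounded uniformly in $\varepsilon$, and is supported in $\varepsilon\le r\le2\varepsilon$. Riemann's formula and i) give $|v(r,t)|\le C(\varepsilon/r)^\beta$ for $r>2\varepsilon$. We conclude by letting $\varepsilon\to0$.\qed

\subsection{Continuation up to a fixed radius}

\begin{pro}\label{pout}(The solution near the singular point)\\
Assume $(A_\theta)$. There exist $\delta>0$ and a positive, continuous, radial solution $u$ of (\ref{gen}) in
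\[
\mathcal D=\{|x|+|t|<\delta\}\setminus\{(0,t)\,|\,\lambda(t)=0\}
\]
which is smooth near the points of $\mathcal D$ lying on the axis, and which satisfies (\ref{prof}).
\end{pro}
{\it Proof:} We work in the strip $(0,1]\times\R$. Fix $0<\beta'<\beta<\gamma$. By i) of lemma \ref{lK}, there is $C_0\ge1$ such that
\begin{equation}\label{C0}
\int_0^r\|K(r,r',\cdot)\|_{L^1}\Big(\frac r{r'}\Big)^a\frac{dr'}{r'}\le C_0\qquad\mbox{for }0\le a\le\beta'.
\end{equation}
Let $\eta\in(0,c_\infty/2)$ be any number such that
\begin{equation}\label{eta}
C_0|\cN'(v)|\le\tfrac12\qquad\mbox{for }|v|\le\eta.
\end{equation}

{\it Step 1: The source term.} We will choose $R\ge1$ large, and then $\delta\in(0,\frac18)$ small. In particular we require that $\lambda<\lambda_{3R}$ and that $3R\lambda$ be $1$-Lipschitz on $[-2\delta,2\delta]$, which is possible by (\ref{lip}). Let $\zeta$ be smooth, with values in $[0,1]$, equal to $1$ on $[-\delta,\delta]$ and supported in $(-2\delta,2\delta)$. In $\Omega_{3R}$ we set
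\[
w=\psi^\inn-c_\infty,\qquad\chi=\chi_0\Big(\frac r{R\lambda(t)}\Big),\qquad H=\zeta(t)\big(L(\chi w)-\cN(\chi w)\big).
\]
Since $Lw=\cN(w)$, the factor multiplying $\zeta$ equals
\[
(D^2\chi+2\alpha D\chi-r^2\partial_{tt}\chi)w+2D\chi\,Dw-2r^2\partial_t\chi\,\partial_tw+\chi\cN(w)-\cN(\chi w).
\]
Hence $H$ vanishes unless $R\lambda(t)\le r\le2R\lambda(t)$, and its extension by zero is smooth in $\{r>0\}$. The functions $D\chi$ and $D^2\chi$ are bounded independently of $R$, and $|\partial_t^jD^i\chi|\le C_{i,j}\lambda^{-j\theta}$. By (\ref{in1}) and (\ref{in2}), we have in $\Omega_{3R}$
\[
|H|+|\chi w|\le C\sup_{\rho\ge R}\big(|q-c_\infty|+|Dq|\big)(\rho)+C_R\lambda^{1-\theta},
\]
where $C$ does not depend on $R$. By lemma \ref{lQ}, we can choose $R$ and then $\delta$ so that the right-hand side is at most $\eta/(2C_0)$ for $|t|\le2\delta$. Since $r$ and $\lambda(t)$ are comparable on the support of $H$, (\ref{in2}) also gives
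\begin{equation}\label{H}
|\partial_t^jH|\le C_jr^{-j\theta}\qquad(j\ge0).
\end{equation}

{\it Step 2: The fixed point.} Define
\begin{equation}\label{it}
v_0=0,\qquad v_{n+1}=\cG\big(H+\cN(v_n)\big).
\end{equation}
By (\ref{C0}) with $a=0$ and (\ref{eta}), this map is a contraction of the ball of radius $\eta$ in the space of bounded continuous functions. So $v_n$ converges uniformly to a function $v$ with $|v|\le\eta$ and $Lv=H+\cN(v)$.

\medskip

{\it Step 3: Matching.} Since $3R\lambda$ is $1$-Lipschitz, the set $\{r<3R\lambda(t),\ r+|t|<\delta\}$ is a union of triangles. On this set, $|\chi w|\le\eta$ and $L(\chi w)=H+\cN(\chi w)$. By iii) of lemma \ref{lK}, $\chi w=\cG(H+\cN(\chi w))$. The contraction estimate then shows that $v=\chi w$ on this set. Therefore the formulas
\[
u=u^\inn\ \mbox{ for }r<3R\lambda(t),\qquad u=r^{-\ell}(c_\infty+v)\ \mbox{ for }r>2R\lambda(t)
\]
are consistent, and they define a solution in $\mathcal D$.

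Let $A\ge3R$. Close enough to $(0,0)$, the function $A\lambda$ is $1$-Lipschitz and $|\chi w|\le\eta$ in $\Omega_A$. The same argument shows that $u=u^\inn$ in the intersection of $\Omega_A$ with a neighborhood of $(0,0)$.

\medskip

{\it Step 4: The profile.} The first identity in (\ref{prof}) is clear. If $(r,t)\to(0,0)$ with $r/\lambda(t)$ bounded, then $u/Q_\lambda\to1$ by step 3 and (\ref{in1}). By lemma \ref{lQ}, it remains to prove that $v\to0$ when $(r,t)\to(0,0)$ and $\lambda(t)/r\to0$. Let $m\le\eta$ be the upper limit of $|v|$ in this regime.

Fix $\varepsilon\in(0,1)$. If $\varepsilon r\le r'\le r$ and $|t'-t|\le r$, then $\lambda(t')/r'\to0$ uniformly, by (\ref{lip}). At such points, eventually $H=0$ and $|v|\le m+o(1)$. The region $r'<\varepsilon r$ contributes $O(\varepsilon^\beta)$ to $\cG(H+\cN(v))$. Hence $m\le\frac12m+C\varepsilon^\beta$ for every $\varepsilon$, and $m=0$.\qed

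\subsection{Regularity across the light cone}

\begin{lem}\label{ls}
If $\lambda$ is admissible, the solution of proposition \ref{pout} is $C^\infty$ in $\mathcal D$.
\end{lem}
{\it Proof:} By the observation which follows proposition \ref{pin}, (\ref{H}) holds for every $\theta$. So $|\partial_t^jH|\le C_{j,a}r^{-a}$ for all $j$ and all $a>0$. We claim that
\begin{equation}\label{ind}
\sup_n\ \sup_{0<r\le1,\ t\in\R}r^a|\partial_t^jv_n|<\infty\qquad\mbox{for all }j\ge1\mbox{ and }0<a\le\beta'.
\end{equation}
We argue by induction on $j$. Since $\cG$ is a convolution in $t$,
\[
\partial_t^jv_{n+1}=\cG\big(\partial_t^jH+\cN'(v_n)\partial_t^jv_n+\Sigma_{j,n}\big).
\]
Here $\Sigma_{1,n}=0$. For $j\ge2$, $\Sigma_{j,n}$ is a finite sum of products of a bounded function and at most $j$ factors $\partial_t^iv_n$, with $1\le i<j$. The induction hypothesis, used with the exponent $a/j$, gives $|\Sigma_{j,n}|\le Cr^{-a}$ uniformly in $n$. By (\ref{C0}) and (\ref{eta}), the numbers $M_n=\sup r^a|\partial_t^jv_n|$ satisfy $M_0=0$ and $M_{n+1}\le C+\frac12M_n$. These bounds justify the differentiation under the integral, and they prove (\ref{ind}). Note that the smallness required of $\eta$ does not depend on $j$.

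Thus all the time derivatives of $v$ are locally bounded in $\{0<r<1\}$. By (\ref{V}) and lemma \ref{lA}, $v$ is smooth there.\qed

\begin{lem}\label{lp}
Let $\lambda=|t|^k$ with $k>1$, and let $s_c<s<s_k$. For a suitable choice of $\beta'$, $\beta$ and $\eta$, the solution of proposition \ref{pout} satisfies
\[
(\varphi u,\partial_t(\varphi u))\in C(\R;H^s\times H^{s-1}(\R^N))\qquad\mbox{for all }\varphi\in C_c^\infty(\mathcal D).
\]
\end{lem}
{\it Proof:} Set $a=k\beta'+\frac12$, and recall that $\kappa=\alpha+\frac12-\beta$. As $\beta'$ and $\beta$ tend to $\gamma$, the sum $a+\kappa$ tends to $s_k$. We fix them so that $a+\kappa\ge s$. With Sobolev norms taken in the variable $t$, define
\[
\|F\|_X=\sup_{0<r\le1}r^{\beta'}\big(\|F(r)\|_{H^a}+r^\kappa\|F(r)\|_{H^{a+\kappa}}\big).
\]
The expression in parentheses is equivalent to $\|\langle\xi\rangle^a\langle r\xi\rangle^\kappa\widehat F(r,\xi)\|_{L^2}$, uniformly in $r\le1$. By ii) of lemma \ref{lK}, and since $\beta'<\beta$, the operator $\cG$ is bounded on $X$.

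The function $H(r,\cdot)$ is supported in $|t|\le r^{1/k}$. By (\ref{H}) with $\theta=1/k$ and interpolation,
\[
\|H(r)\|_{H^b}\le C_br^{(1/2-b)/k}\qquad\mbox{for all real }b\ge0.
\]
Since $(\frac12-a)/k=-\beta'$ and $k>1$, we get $\|H\|_X<\infty$.

As $\cN$ vanishes to second order at $0$, the Moser estimates give $\|\cN(v_n)\|_X\le C\eta\|v_n\|_X$, with $C$ independent of $\eta$, $R$ and $\delta$. If $\eta$ is small enough, the sequence (\ref{it}) is therefore bounded in $X$. Hence $v\in L^\infty_{loc}((0,1];H^s(\R))$. By (\ref{V}) and lemma \ref{lA}, we obtain the conclusion away from the axis. Near the axis, $u$ is smooth.\qed

\subsection{Proof of the existence results}

{\it Proof of theorem \ref{t1} and of i) of theorem \ref{t2}:} Let $u$ be given by proposition \ref{pout} and by lemma \ref{ls} or lemma \ref{lp}. It only remains to cut it off in space.

Let $\varphi$ be smooth and radial, equal to $1$ for $r\le\frac\delta2$ and to $0$ for $r\ge\frac{3\delta}4$. Let $\varphi_1$ be smooth and radial, equal to $\varphi$ for $r\ge\frac\delta4$ and to $0$ for $r\le\frac\delta8$. The data $\varphi_1(u,\partial_tu)(-T)$ are bounded in $H^1\times L^2$, uniformly in $T\in(0,\frac\delta8)$. During a time $\frac\delta{16}$, their evolution stays supported in $r\ge\frac\delta{16}$, where (\ref{gen}) is a regular one-dimensional semilinear wave equation. So they generate a bounded solution $\tilde u$ on a time interval of length $T_1\in(0,\frac\delta{16})$, independent of $T$. This solution is $C^2$ when the data are smooth.

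Fix $T<T_1$. By finite speed of propagation, $\tilde u=u$ for $\frac\delta4+T<r<\frac\delta2-T$ and $-T\le t\le0$. The function equal to $u$ for $r\le\frac{3\delta}8$ and to $\tilde u$ for $r\ge\frac{3\delta}8$ is thus the solution with data
\[
(u_0,u_1)=\varphi\,(u,\partial_tu)(-T).
\]
It has all the stated properties.\qed

\no{\it Proof of corollary \ref{c1}:} Take a locally finite partition of unity $(\chi_j)$ of $(-2,0)$, made of smooth compactly supported functions. If the numbers $\varepsilon_j>0$ are small enough, $m=\sum\varepsilon_j\chi_j$ is smooth on $\R$, vanishes at $0$, and satisfies $0<m\le\Theta^{-1/\ell}$ on $[-1,0)$. We apply theorem \ref{t1} with $\lambda=e^{-1/m}\le m$.\qed

\section{Optimality of the regularity threshold}

This section proves ii) of theorem \ref{t2}. We assume $\alpha^2<\mu$ and set
\[
\omega=\sqrt{\mu-\alpha^2}>0,\qquad z=\alpha+i\omega,
\]
so that $s_k=1+k\alpha$. We argue by contradiction and suppose that $s>s_k$. Decreasing $s$, we may assume that it is not an integer.

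We reverse time, so that the light cone is $\{r\le t\}$ and $\lambda$ is increasing for small $t>0$. The hypothesis on $\lambda$ gives $\lambda(at)/\lambda(t)\to a^k$ for each $a>0$. The function $v=r^\ell u-c_\infty$ is continuous for $r>0$, and
\begin{equation}\label{hyp}
v(r,t)=q(r/\lambda(t))-c_\infty+o(1)\qquad\mbox{as }t\to0,\mbox{ uniformly in }0<r\le t.
\end{equation}
For small $\sigma_0$, the function $v$ is thus bounded in the triangle $\{r<t<\sigma_0-r\}$. There, $|\cN(v)|\le Cv^2$, and $v=\cG\cN(v)$ by iii) of lemma \ref{lK}.

We study $v$ on the segments $t+r=\sigma$, which end on the light cone. Define
\[
v_\sigma(x)=v\Big(\sigma\frac{1-x}2,\sigma\frac{1+x}2\Big)\quad\mbox{for }0<x<\tfrac12,\qquad e(\sigma)=\Big(\frac{\lambda(\sigma)}\sigma\Big)^\alpha.
\]
We first compute the limits of $v_\sigma/e(\sigma)$. We then show that they must belong to $H^s$, and finally that they do not.

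\subsection{The wave attached to the concentrating profile}

For $a>0$, let
\[
\Phi(a)=\int_0^2\big(y(2-y)\big)^{-1/2-i\omega}(a+y)^{kz}\,dy.
\]

\begin{lem}\label{l41}
i) Near the vertex of the cone, $|v(r,t)|\le C\min\big(1,(\lambda(t+r)/r)^\alpha\big)$. In particular, $\|v_\sigma\|_{L^\infty}\le Ce(\sigma)$.

ii) There is a complex number $b\ne0$ such that for each $x\in(0,\frac12)$, with $\hat r=\frac{1-x}2$,
\[
v_\sigma(x)={\rm Re}\Big[b\Big(\frac{\lambda(\sigma)}\sigma\Big)^z\hat r^{(k-1)z}\,\Phi(x/\hat r)\Big]+o(e(\sigma))\qquad\mbox{as }\sigma\to0.
\]
\end{lem}
{\it Proof:} i) Fix a small $\sigma$, and let $m(r)=\sup\{|v(r,t)|\ |\ r<t\le\sigma-r\}$. By i) of lemma \ref{lK} with $\beta=\alpha$,
\begin{equation}\label{m}
r^\alpha m(r)\le C_1\int_0^rr'^\alpha m(r')^2\frac{dr'}{r'}.
\end{equation}
By (\ref{hyp}), $m$ is bounded, and there is $R$, independent of $\sigma$, such that $C_1m(r)\le\frac\alpha4$ for $r\ge R\lambda(\sigma)$. Gronwall's lemma gives $m(r)\le C(\lambda(\sigma)/r)^{3\alpha/4}$. Inserting this in (\ref{m}) for $r'\ge\lambda(\sigma)$, we get i).

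\medskip

ii) We first show that
\[
I=\int_0^\infty\rho^z\,\cN(q(\rho)-c_\infty)\frac{d\rho}\rho
\]
is not zero. The integral converges by lemma \ref{lQ}. The real function $f=q-c_\infty$ solves $(D+z)(D+\bar z)f=\cN(f)$. So $Y=\rho^z(D+\bar z)f$ satisfies $DY=\rho^z\cN(f)$. It tends to $0$ as $\rho\to0$, hence to $I$ as $\rho\to\infty$. It never vanishes, because $(f,Df)\ne(0,0)$ by uniqueness for the ODE. Moreover $|Y|\ge\omega\rho^\alpha|f|$, so that $|DY|\le C|f||Y|$. As $\int_1^\infty|f|\frac{d\rho}\rho<\infty$, it follows that $I\ne0$.

Now let $r=\sigma\hat r$ and $t=\sigma-r$. In the identity $v=\cG\cN(v)$, we substitute
\[
t'=t-r+ry=\sigma(x+\hat ry),\qquad r'=\lambda(\sigma)\rho.
\]
This gives
\[
v_\sigma(x)=\frac12\int_0^2\!\!\int_{r'<r(1-|y-1|)}\Big(\frac{r'}r\Big)^{\alpha-1/2}P(Z)\,\cN(v(r',t'))\,\frac{d\rho}\rho\,dy,
\]
where $Z=\big(r^2y(2-y)+r'^2\big)/(2rr')$. By i) and the bound $|P(Z)|\le CZ^{-1/2}$, the integrand divided by $e(\sigma)$ is dominated by
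\[
C\big(y(2-y)\big)^{-1/2}\rho^\alpha\min(1,\rho^{-2\alpha}),
\]
which is integrable for $\frac{d\rho}\rho\,dy$.

For fixed $(\rho,y)$ and $\sigma\to0$, we have $Z\sim ry(2-y)/(2r')\to\infty$. Since $P$ is a nonzero real solution of Legendre's equation,
\[
P(Z)=Z^{-1/2}\big({\rm Re}(b_0Z^{-i\omega})+o(1)\big)\qquad\mbox{with }b_0\ne0.
\]
Also, $v(r',t')\to q\big(\rho(x+\hat ry)^{-k}\big)-c_\infty$ by (\ref{hyp}). We apply dominated convergence to the difference between the integrand and its leading term. In the leading term, the integral in $\rho$ equals $(x+\hat ry)^{kz}I$. This yields ii), with $b=2^{-1/2+i\omega}b_0I$.\qed

\subsection{Propagation of regularity towards the vertex}

\begin{lem}\label{l42}
For small $\sigma$, we have $\|v_\sigma\|_{H^s(0,1/2)}\le Ce(\sigma)$.
\end{lem}
{\it Proof:} We use the coordinates $\sigma=t+r$ and $\tau=t-r$. By (\ref{V}), the function $V=r^{\alpha+1/2}v$ satisfies
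\begin{equation}\label{null}
\partial_\sigma\partial_\tau V=F,\qquad F=-\tfrac14r^{\alpha-3/2}\big((\nu^2-\tfrac14)v+\cN(v)\big).
\end{equation}
In a neighborhood of $\{0<\sigma\le\sigma_0,\ 0\le\tau\le\frac\sigma2\}$, the solution $u$ is positive, so the nonlinearity is smooth. By (\ref{reg}) and lemma \ref{lA}, $V$ and $F$ belong to $H^s_{loc}$ there.

Let $[\cdot]_{a,J}$ denote the homogeneous (Gagliardo) seminorm of $H^a(J)$, and set
\[
Y(\sigma)=[\partial_\tau V(\sigma,\cdot)]_{s-1,(0,\sigma/2)}.
\]
By Fubini's theorem and (\ref{null}), $Y$ is finite and locally bounded. The seminorm increases with the interval, so
\[
Y(\sigma)\le Y(\sigma_0)+\int_\sigma^{\sigma_0}[F(\sigma',\cdot)]_{s-1,(0,\sigma'/2)}\,d\sigma'.
\]
By scaling, $Y(\sigma)=\sigma^{s_c-s}[\hat r^{\alpha+1/2}v_\sigma]_{s,(0,1/2)}$. Together with i) of lemma \ref{l41}, this gives
\begin{equation}\label{eq}
\|v_\sigma\|_{H^s}\le C\big(\sigma^{s-s_c}Y(\sigma)+e(\sigma)\big).
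\end{equation}
Let $E(\sigma)=\sigma^{s_c-s}e(\sigma)$, and fix $0<\varepsilon<\frac12(s-s_k)$. We use scaling and the Moser estimate, then interpolation of $H^{s-1}$ between $L^2$ and $H^s$, and (\ref{eq}). We find
\[
\sigma[F(\sigma,\cdot)]_{s-1,(0,\sigma/2)}\le C\sigma^{s_c-s}\|v_\sigma\|_{H^{s-1}}\le\varepsilon Y(\sigma)+C_\varepsilon E(\sigma).
\]
Since $\sigma E'/E\to s_k-s<-2\varepsilon$, we may decrease $\sigma_0$ so that $E(\sigma')\le(\sigma/\sigma')^{2\varepsilon}E(\sigma)$ for $\sigma\le\sigma'\le\sigma_0$. By Gronwall's lemma,
\[
Y(\sigma)\le\Big(\frac{\sigma_0}\sigma\Big)^\varepsilon Y(\sigma_0)+C\int_\sigma^{\sigma_0}\Big(\frac{\sigma'}\sigma\Big)^\varepsilon E(\sigma')\frac{d\sigma'}{\sigma'}\le CE(\sigma).
\]
The lemma follows from (\ref{eq}).\qed

\no{\it Proof of ii) of theorem \ref{t2}:} The function $\lambda(\sigma)/\sigma$ is continuous and tends to $0$. Hence $(\lambda(\sigma)/\sigma)^{i\omega}$ takes any given value of modulus one along a sequence $\sigma_n\to0$. By lemmas \ref{l41} and \ref{l42} and weak compactness, the real and imaginary parts of $\hat r^{(k-1)z}\Phi(x/\hat r)$ both belong to $H^s(0,\frac12)$. After a smooth change of variable, we obtain $\Phi\in H^s(0,1)$.

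Fix an integer $n>s$. We differentiate $n$ times under the integral which defines $\Phi$, and substitute $y=ay'$. As $a\to0$, this gives
\[
\Phi^{(n)}(a)=(c+o(1))\,a^{kz+1/2-i\omega-n},
\]
where
\[
c=2^{-1/2-i\omega}\ \frac{\Gamma(\frac12-i\omega)\,\Gamma(n-kz-\frac12+i\omega)}{\Gamma(n-kz)}\ \prod_{j=0}^{n-1}(kz-j).
\]
The constant $c$ is not zero, because $kz$ is not real. Choose $\varphi\in C_c^\infty(0,1)$ with $\int\varphi(a)a^{kz+1/2-i\omega-n}da\ne0$. For small $\varepsilon$ and some $c'>0$,
\[
c'\varepsilon^{k\alpha+3/2-n}\le\Big|\int\Phi^{(n)}(a)\varphi(a/\varepsilon)\,da\Big|\le C\|\Phi\|_{H^s(0,1)}\|\varphi(\cdot/\varepsilon)\|_{H^{n-s}(\R)}\le C\varepsilon^{s+1/2-n}.
\]
Letting $\varepsilon\to0$, we get $s\le1+k\alpha=s_k$. This contradiction ends the proof.\qed

\appendix

\section{Exchanging the two variables}

\begin{lem}\label{lA}
Let $O\subset\R^2$ be open and $s\ge1$. Let $V\in C(O)$ solve $\partial_{xx}V-\partial_{yy}V=F(x,y,V)$ in the sense of distributions, where $F$ is smooth near the graph of $V$. Assume that $\varphi V\in L^2_xH^s_y$ for all $\varphi\in C_c^\infty(O)$. Then $V\in H^s_{loc}(O)$, and $(\varphi V,\partial_y(\varphi V))\in C_y(H^s_x\times H^{s-1}_x)$ for all such $\varphi$.
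\end{lem}
{\it Proof:} Suppose that $V\in H^a_{loc}$ for some $a\in[0,s]$, which is true for $a=0$. By the Moser estimate, $F(x,y,V)\in H^a_{loc}$. Hence
\begin{equation}\label{box}
(\partial_{xx}-\partial_{yy})(\varphi V)\in H^{a-1}(\R^2).
\end{equation}
Let $(\xi_1,\xi_2)$ be the frequencies dual to $(x,y)$. In the region $|\xi_1|\le2\langle\xi_2\rangle$, the $H^s(\R^2)$ norm of $\varphi V$ is controlled by its $L^2_xH^s_y$ norm. In the complement, $\xi_1^2-\xi_2^2\ge c(1+\xi_1^2+\xi_2^2)$, so (\ref{box}) controls its $H^{a+1}$ norm. Thus $V\in H^{\min(s,a+1)}_{loc}$, and after finitely many steps $V\in H^s_{loc}$.

Now (\ref{box}) holds with $a=s$, and $H^{s-1}(\R^2)\subset L^2_yH^{s-1}_x$. Since $\varphi V$ has compact support, Duhamel's formula in the variable $y$ gives the last assertion.\qed

\end{document}
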